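\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Amp}{\textsc{Amplify}}
\newcommand{\yes}{\mathrm{yes}}
\newcommand{\no}{\mathrm{no}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}

\title{Quantum State Certification with Preparation Queries:\\ Optimal Bounds and Sample--Query Trade-offs}
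\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the testing of a $d$-dimensional quantum state when the tester can run the circuit that prepares it, forwards and backwards (purified query access). For the three basic problems of mixedness testing, certification and closeness testing at trace distance $\eps$, the known bounds were $O(d/\eps)$ and $\Omega(\sqrt d/\eps)$ queries. We show that the query complexity of all three is
\[
\Theta\left(\min\left\{\frac{d^{2/3}}{\eps^{4/3}},\ \frac d\eps\right\}\right).
\]
More generally, suppose the tester also holds $m$ copies of the state. We give a tester that makes $O(d/(\sqrt m\,\eps^2))$ queries, and prove that the minimum of these three expressions is optimal for every $m\ll d/\eps^2$. In Hilbert--Schmidt distance $\delta$, we obtain the tight bound $\Theta(\min\{\delta^{-4/3},\sqrt d/\delta\})$.

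The tester carries to quantum states an idea that Black and Ye used for verification queries: store many cheap samples, turn their collision statistic into the bias of a coin, and spend expensive queries only on that coin. The lower bound records the queries and shows that the recorded statistic cannot grow quickly.
\end{abstract}

\tableofcontents

\section{Introduction}

A device that is meant to produce a quantum state $\sigma$ has to be checked. In the usual formulation, the tester receives independent copies of the state $\rho$ that the device really produces. Then $\Theta(d/\eps^2)$ copies are necessary and sufficient to tell $\rho=\sigma$ from trace distance $\eps$ \cite{OW15,BOW19}. If the device is a circuit on a quantum computer, the tester can do more. It can keep the registers that the circuit would discard, and it can run the circuit in reverse. This kind of access is more demanding than obtaining a copy, so it is natural to count the two resources separately. We address the following question.

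\begin{center}
\emph{How many runs of a preparation circuit does it take to certify its output,\\ and how far can plain copies replace them?}
\end{center}

\paragraph{The Purified Query Model.}
An \emph{oracle} for a state $\rho$ on $\CC^d$ is a unitary $U$ on $\CC^d\otimes\CC^b$ such that $U\ket0$ has reduced state $\rho$ on $\CC^d$. A \emph{query} is one use of $U$ or $U^\dagger$, possibly controlled. A tester must be correct for every oracle for $\rho$. This is the model of Gily\'en and Li \cite{GL20}. We also allow \emph{samples}, that is, copies of $\rho$. One query yields one sample.

\paragraph{Comparison with Earlier Bounds.}
Gily\'en and Li \cite{GL20} tested closeness of two states with $O(d/\eps)$ queries. Chen, Wang and Zhang \cite{CWZ25} proved that mixedness testing and certification need $\Omega(\sqrt d/\eps)$ queries, and list both problems among those whose optimal bound is not yet known. To our knowledge these were the best bounds. For constant $\eps$, it was thus open whether queries beat copies at all.

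\paragraph{On Verification Queries.}
Black and Ye \cite{BY25} studied a classical setting with a cheap resource and an expensive one: samples from a contaminated source, and queries that verify a sample. Their testers draw $m$ samples, remove the influence of heavy elements, and write the collision statistic as the bias of a coin that can be flipped with $O(1)$ queries. More samples make the bias easier to detect, and uniformity over $[n]$ is tested with $O(n/(m\eps^4\lambda^2))$ queries when a $\lambda$ fraction of the data is clean. We follow this plan. Swaps take the place of collisions, and the coin is flipped coherently.

\subsection{Our Results: Testing States with Samples and Queries}

We use the following terminology.
\begin{itemize}
\item States $\rho,\sigma$ are \emph{$\eps$-far} if $\frac12\norm{\rho-\sigma}_1\ge\eps$.
\item A tester must accept if $\rho=\sigma$ and reject if they are $\eps$-far, each with probability at least $2/3$. It is \emph{one-sided} if it always accepts when $\rho=\sigma$.
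\item In \emph{closeness testing} both states are unknown. In \emph{certification} $\sigma$ is an arbitrary known state. In \emph{mixedness testing} $\sigma=I/d$. Each problem is a special case of the one before it.
\end{itemize}

\begin{theorem}\label{thm:main}\emph{(Query complexity.)}
For all $d\ge2$ and $0<\eps\le1/12$, mixedness testing, certification and closeness testing have query complexity $\Theta(\min\{d^{2/3}/\eps^{4/3},\,d/\eps\})$.
\end{theorem}

\paragraph{Tight Sample vs.\ Query Trade-offs.}
Theorem~\ref{thm:main} is the balanced point of a trade-off. The upper bound is dimension-free in the Hilbert--Schmidt norm.

\begin{theorem}\label{thm:ub}\emph{(Closeness testing upper bound.)}
For all $\delta\in(0,1]$ and $1\le m\le\delta^{-2}$, there is a one-sided tester for $\rho=\sigma$ versus $\norm{\rho-\sigma}_2\ge\delta$ that uses $O(m)$ samples and $O(1/(\sqrt m\,\delta^2))$ queries. In particular, for $1\le m\le d/\eps^2$, closeness can be tested with $O(m)$ samples and $O(d/(\sqrt m\,\eps^2))$ queries.
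\end{theorem}

\begin{theorem}\label{thm:lb}\emph{(Mixedness testing lower bound.)}
There is a constant $c>0$ such that for all $d\ge2$ and $0<\eps\le1/12$, every mixedness tester with $m\le cd/\eps^2$ samples makes
\[
\Omega\left(\min\left\{\frac d\eps,\ \frac{d^{2/3}}{\eps^{4/3}},\ \frac{d}{\sqrt m\,\eps^2}\right\}\right)
\]
queries. The hard oracles act on $O(\log(d/\eps))$ qubits.
\end{theorem}

Each of the three terms is attained by a tester, and with $O(d/\eps^2)$ samples no queries are needed \cite{BOW19}. So the trade-off is determined up to constant factors.

\paragraph{Hilbert--Schmidt Distance and Low Rank.}
The same arguments settle the other testing problem for states considered in \cite{GL20}, in its non-tolerant form.

\begin{corollary}\label{cor:hs}
For $d\ge2$ and $0<\delta\le1/9$, deciding whether $\rho=\sigma$ or $\norm{\rho-\sigma}_2\ge\delta$ has query complexity $\Theta(\min\{\delta^{-4/3},\sqrt d/\delta\})$. If $\sigma$ has rank at most $k$, closeness in trace distance can be tested with $O(k^{2/3}/\eps^{4/3})$ queries in any dimension.
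\end{corollary}

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
&\textbf{Earlier upper bound}&\textbf{Earlier lower bound}&\textbf{This work (tight)}\\\hline
\textbf{Trace}&$d/\eps$ \cite{GL20}&$\sqrt d/\eps$ \cite{CWZ25}&$\min\{d^{2/3}/\eps^{4/3},\,d/\eps\}$\\\hline
\textbf{Hilbert--Schmidt}&$\min\{\delta^{-2},\sqrt d/\delta\}$ \cite{GL20}&$1/\delta$ \cite{LWL24}&$\min\{\delta^{-4/3},\sqrt d/\delta\}$\\\hline
\end{tabular}
\caption{\small Query complexity without samples, up to constant factors.}
\end{table}

\paragraph{Paper organization.}
Section~\ref{sec:tech} outlines the proofs and Section~\ref{sec:prelim} collects standard tools. The upper bounds are proved in Section~\ref{sec:ub} and the lower bounds in Section~\ref{sec:lb}.

\subsection{Discussion and Open Questions}

Our hard oracles have a purifying register of dimension $\mathrm{poly}(d/\eps)$. Does the lower bound survive the promise that this register has dimension exactly $d$? Does it survive access to the complex conjugate of the oracle, which helps for some tasks \cite{TWZ25}? It would also be interesting to find the complexity of certification as a function of the known state $\sigma$.

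\subsection{Related Work and Comparison with Other Models}

\paragraph{On Classical Distributions.}
Drawing samples and then running amplitude estimation against them is an established method for classical inputs \cite{BHT98,BHH11}. Canonne, Kothari and O'Donnell \cite{CKO25} used it to test uniformity over $[n]$ with $O(n^{1/3}/\eps^{4/3})$ queries when $\eps\ge1/\sqrt n$, and $O(\sqrt n/\eps)$ queries always suffice \cite{LWL24}. Theorem~\ref{thm:main} has the same form with $n=d^2$. The method of \cite{BHT98,BHH11,CKO25} stores the samples as a classical table, which is impossible when the eigenbasis is unknown.

\paragraph{Contrasting with Estimation.}
For estimating the trace distance, the nearly linear dependence on the rank in known query algorithms is essentially optimal \cite{Wan26}. Testing is therefore polynomially easier than estimation in this model.

\paragraph{Additional Related Work.}
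Sums of swaps are the statistic behind the copy-optimal tester of \cite{BOW19}. Products of partial swaps are the basis of density matrix exponentiation \cite{LMR14}, with signs in \cite{KLL17}. Block-encoding $\rho-\sigma$ and applying it to a purification, as in our test for heavy differences, is from \cite{LC19,GL20}. Our lower bound is a hybrid argument \cite{BBBV97} on a purified oracle, in the spirit of the recording techniques of \cite{Zha19,MH25}. Replacing the reflection about a Haar-random state by an operation on a symmetric subspace goes back to \cite{JLS18,AMR20}. The new ingredients are the analysis of the coin (Lemma~\ref{lem:coin}) and the comparison of the two recorded oracles through an energy (Lemmas~\ref{lem:cost} and~\ref{lem:speed}).

\section{Technical Overview}\label{sec:tech}

\subsection{Upper Bounds}

Let $\Delta=(\rho-\sigma)/2$. A \emph{signed sample} is a copy of $\rho$ marked $+$ or a copy of $\sigma$ marked $-$, chosen by a fair coin. The swap of two signed samples, times their signs, has expectation $\tr\Delta^2$. Store $m$ signed samples and prepare one more with the oracle. The sum of its $m$ signed swaps with the stored ones has mean $m\tr\Delta^2$ and typical size $\sqrt m$. This suggests a coin of bias $\sqrt m\tr\Delta^2$, which amplitude amplification detects with $O(1/(\sqrt m\tr\Delta^2))$ queries.

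There are two obstacles. The sum has norm $m$, not $\sqrt m$. Also, we cannot afford to renew the stored samples, so they must survive all the flips.

For the first, we replace the sum by a product of partial swaps of angle about $1/\sqrt m$, which is unitary. Uncomputing the fresh sample leaves an operator $N$ on the stored samples, and $N=0$ if $\rho=\sigma$. For the second, we show that the stored state is an approximate eigenvector of $N$, with squared error at most $\tr(\mu\Delta^2)$ where $\mu=(\rho+\sigma)/2$. If this quantity is large, we can detect it directly. That test does the job that flattening does in \cite{BY25}.

\subsection{Lower Bounds}

Two standard methods stop at $\sqrt d/\eps$. Sample-to-query lifting \cite{WZ25,TWZ25} gives the square root of the copy complexity. A degree bound does no better, since a Chebyshev polynomial of degree $O(\sqrt d/\eps)$ in $\tr\rho^2-1/d$ separates the two cases.

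We compare $I/d$ with the reduced state of a random unit vector in $\CC^d\otimes\CC^r$, where $r\approx d/\eps^2$. Both are purified at random. Up to a small error, a query then opens or closes a \emph{record}, a register entangled with the algorithm but out of its reach. For the random state, closing a record has an error of $1/\sqrt{dr}$, which accounts for the term $d/\eps$.

The two recorded oracles act on the same space. They differ by $1/r$ times a centered sum of swaps between the new record and the old ones. We call the mean square of this sum the \emph{energy}. An algorithm can bias its records, but we prove that after $m$ samples and $q$ queries the energy is $O(m+q+q^2/d^2)$. For $q\le\sqrt{dr}$, distinguishing therefore requires $q\sqrt{m+q}=\Omega(r)$ or $q=\Omega(\sqrt{dr})$.

\section{Preliminaries}\label{sec:prelim}

We write $\norm\cdot_p$ for Schatten norms, $\norm\cdot$ for the norm of a vector, and $(n)_k=n(n+1)\cdots(n+k-1)$. The swap of two $d$-dimensional systems $i,j$ is $S_{ij}$. If $E$ acts on system $0$ and on other systems different from $j$, then
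\begin{equation}\label{eq:swap}
\tr_0[S_{0j}E]=E^{(0\to j)},
\end{equation}
where the right side is $E$ with system $j$ in place of system $0$. An operator that acts only on system $0$ can be moved cyclically inside $\tr_0$. The three lemmas of this section are proved in Appendix~\ref{sec:omitted}.

\subsection{Amplitude Amplification}

We use the method of \cite{BBHT98} in a form that needs no reflection about the input.

\begin{lemma}\label{lem:amp}
Let $\cU$ be unitary, let $\Pi,\Pi'$ be projectors, and let $N=\Pi'\cU\Pi$ and $\eta\in(0,1]$. There is a procedure $\Amp(N,\eta)$ that uses $\cU$ and $\cU^\dagger$ a total of $O(1/\eta)$ times on one input $\xi$ in the range of $\Pi$, possibly entangled with a reference. If $N=0$, it never fires. In general it fires with probability at least $\frac14\norm{\Pi_\eta\xi}^2$, where $\Pi_\eta$ projects onto the eigenvalues of $(N^\dagger N)^{1/2}$ that are at least $\eta$.
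\end{lemma}

\subsection{Random States}

Let $r\ge d\ge2$, let $\varphi$ be uniform among complex $d\times r$ matrices with $\norm\varphi_2=1$, and let $\rho=\varphi\varphi^\dagger$. This is the induced measure of \cite{ZS01}. For a set $S$ of $k$ systems, put $\Gamma_S=\EX[(d\rho)^{\otimes S}]$. Since $\rho$ is almost surely invertible, $\Gamma_S$ is positive definite. The $k$-th moment of a uniform unit vector in $\CC^{dr}$ is the sum of all permutation operators divided by $(dr)_k$. Hence
\[
\Gamma_S=\frac{d^k}{(dr)_k}\sum_{\pi\in\mathrm{Sym}(S)}r^{\mathrm{cycles}(\pi)}\,\pi ,
\]
which is a real symmetric matrix. The case $k=2$ gives
\begin{equation}\label{eq:purity}
\EX\norm{\rho-I/d}_2^2=\EX\tr\rho^2-\frac1d=\frac{d+r}{dr+1}-\frac1d\le\frac1r .
\end{equation}
For $y\notin S$, each permutation of $S\cup\{y\}$ is uniquely $\pi$ or $S_{jy}\pi$ with $\pi\in\mathrm{Sym}(S)$ and $j\in S$. This gives Jucys's recursion \cite{Juc74}:
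\begin{equation}\label{eq:jucys}
\Gamma_{S\cup\{y\}}=R_{S,y}\,\Gamma_S,\qquad
R_{S,y}=I+\frac{Y_{S,y}}{r+k/d},\qquad
Y_{S,y}=\sum_{j\in S}\left(S_{jy}-\frac Id\right).
\end{equation}
The operator $Y_{S,y}$ commutes with all permutations of $S$. So $R_{S,y}$ commutes with $\Gamma_S$ and is positive definite.

\begin{lemma}\label{lem:far}
With probability at least $1/36$, $\norm{\rho-I/d}_1\ge\frac16\sqrt{d/r}$.
\end{lemma}

\begin{lemma}\label{lem:sphere}
Let $\varphi$ be a uniform unit vector in $\CC^n$, and let $h_1,\dots,h_n$ be homogeneous holomorphic polynomials of degree $k\ge1$. With $\partial_a=\partial/\partial\varphi_a$,
\[
\EX\left|\sum_a\bar\varphi_ah_a-\frac1{n+k-1}\sum_a\partial_ah_a\right|^2\le\frac1n\sum_a\EX|h_a|^2 .
\]
\end{lemma}

\section{Closeness Testing}\label{sec:ub}

In this section we prove Theorem~\ref{thm:ub}. Let $\Delta=(\rho-\sigma)/2$ and $\mu=(\rho+\sigma)/2$, and let $\psi_\rho,\psi_\sigma$ be the purifications prepared by the two oracles. One controlled query to each oracle implements a unitary $U_\pm$ with
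\[
U_\pm\ket0=\ket\Phi=\tfrac1{\sqrt2}\left(\ket0\ket{\psi_\rho}\ket0+\ket1\ket{\psi_\sigma}\ket1\right).
\]
We call the first qubit the \emph{sign}, and write $Z$ for the Pauli operator on it. The reduced state of $\Phi$ on the sign and the $d$-dimensional system is a signed sample, which can be made from one sample. We analyze signed samples as copies of $\Phi$, and never act on their purifying parts. If $E$ acts on the system of register $j$ and on other registers, then
\begin{equation}\label{eq:sign}
\bra\Phi_jZ_jE\ket\Phi_j=\tr_j[\Delta_jE],\qquad \bra\Phi_jE\ket\Phi_j=\tr_j[\mu_jE].
\end{equation}

\paragraph{The coin.}
Registers $1,\dots,k$ hold signed samples, and register $0$ is a work register. Since $Z_jS_{0j}$ is a Hermitian involution, the operator
\[
W_j=\frac{\sqrt k\,I+iZ_jS_{0j}}{\sqrt{k+1}}
\]
is unitary. Take the unitary $U_\pm^\dagger Z_0W_k\cdots W_1U_\pm$, where $U_\pm$ acts on register $0$. It costs $O(1)$ queries. By \eqref{eq:sign}, its block from $\ket0_0$ to $\ket0_0$ is
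\[
N_k=\tr_0[\Delta_0W_k\cdots W_1].
\]
The corresponding block of the inverse unitary is $N_k^\dagger$.

\begin{lemma}\label{lem:coin}
Let $\Lambda=(\sqrt k\,I+i\Delta)/\sqrt{k+1}$ and $\nu_k=\tr(\Delta\Lambda^k)$.
\begin{enumerate}
\item If $\norm\Delta_\infty\le1/\sqrt k$, then $|\nu_k|\ge\frac13\sqrt k\tr\Delta^2$.
\item Always, $\norm{(N_k-\nu_k)\Phi^{\otimes k}}^2\le\tr(\mu\Delta^2)$.
\end{enumerate}
\end{lemma}

We defer the proof to Section~\ref{sec:ub-deferred}.

\paragraph{Heavy differences.}
By \eqref{eq:swap} and \eqref{eq:sign}, the block of $U_\pm^\dagger Z_0S_{01}U_\pm$ from $\ket0_0$ to $\ket0_0$ is $\Delta$ acting on system $1$. Precede this unitary by $U_\pm$ on register $1$, and start that register in $\ket0$. We get a block $N_{\mathrm{heavy}}=\Delta\ket\Phi\bra0$ that costs $O(1)$ queries and has the single singular value $\sqrt{\tr(\mu\Delta^2)}$.

The tester is as follows.

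\begin{mdframed}
\begin{enumerate}
\item Round $m$ down to a power of $4$, and set $\eta=\sqrt m\,\delta^2/12$.
\item \textbf{(Heavy test.)} Run $\Amp(N_{\mathrm{heavy}},\eta/10)$ on $\ket0$.
\item \textbf{(Collision tests.)} For $\ell=0,\dots,\log_4m$, draw $k=m/4^\ell$ signed samples and run $\Amp(N_k^\dagger,2^\ell\eta/2)$ on them.
\item Perform steps 2 and 3 seven times. \textbf{Reject} if any call fires, and \textbf{accept} otherwise.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
\emph{Complexity.} Every threshold is at most $1$, since $2^\ell\eta\le m\delta^2/12$. Summing geometric series gives $O(m)$ samples and $O(1/\eta)$ queries.

\emph{Completeness.} If $\rho=\sigma$, then $\Delta=0$. All the blocks vanish and no call fires.

\emph{Soundness.} Suppose $\tr\Delta^2\ge\delta^2/4$. If $\sqrt{\tr(\mu\Delta^2)}\ge\eta/10$, then step 2 fires with probability at least $1/4$. Assume otherwise.

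Let $\ell$ be the least index for which $k=m/4^\ell$ satisfies $\norm\Delta_\infty\le1/\sqrt k$. It exists because $k=1$ qualifies. We claim that $|\nu_k|\ge2^\ell\eta$. For $\ell=0$ this is Lemma~\ref{lem:coin}(1). For $\ell\ge1$, minimality gives $\tr\Delta^2\ge\norm\Delta_\infty^2>1/(4k)$. The same lemma and $m\delta^2\le1$ then give
\[
|\nu_k|\ge\frac1{12\sqrt k}=\frac{2^\ell}{12\sqrt m}\ge2^\ell\eta .
\]
Let $\Pi_<$ project onto the eigenvalues of $(N_kN_k^\dagger)^{1/2}$ below $|\nu_k|/2$, so that $\norm{\Pi_<N_k}_\infty\le|\nu_k|/2$. By Lemma~\ref{lem:coin}(2),
\[
|\nu_k|\,\norm{\Pi_<\Phi^{\otimes k}}\le\norm{\Pi_<N_k\Phi^{\otimes k}}+\frac\eta{10}\le0.6\,|\nu_k| .
\]
By Lemma~\ref{lem:amp}, this call fires with probability at least $(1-0.6^2)/4=0.16$. In either case the tester rejects with probability at least $1-0.84^7>2/3$.

For the last sentence of the theorem, take $\delta=\eps/\sqrt d$ and use $\norm{\rho-\sigma}_1\le\sqrt d\,\norm{\rho-\sigma}_2$.
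\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main} and Corollary~\ref{cor:hs}]
Take $m=\lfloor\delta^{-4/3}\rfloor$ and produce the samples with queries. This costs $O(\delta^{-4/3})$ queries. The bound $O(\sqrt d/\delta)$ is from \cite{GL20}. It also follows by using a maximally entangled state in place of $\Phi$ in $N_{\mathrm{heavy}}$, which makes the singular value $\norm\Delta_2/\sqrt d$. Setting $\delta=\eps/\sqrt d$ gives the bounds in trace distance.

If $\sigma$ has rank at most $k$, then $\rho-\sigma$ has at most $k$ negative eigenvalues. So $\frac12\norm{\rho-\sigma}_1\le\sqrt k\,\norm{\rho-\sigma}_2$, and we may take $\delta=\eps/\sqrt k$.
\end{proof}

\subsection{Deferred Proof for Closeness Testing}\label{sec:ub-deferred}

\begin{proof}[Proof of Lemma~\ref{lem:coin}]
(1) An eigenvalue $\lambda$ of $\Delta$ gives an eigenvalue of $\Lambda^k$ with modulus at least $(1+1/k)^{-k/2}\ge e^{-1/2}$ and argument $\theta=k\arctan(\lambda/\sqrt k)$. Since $|\lambda|\le1/\sqrt k$, the argument has the sign of $\lambda$, and $\frac\pi4\sqrt k|\lambda|\le|\theta|\le1$. Using $\sin u\ge u\sin1$ on $[0,1]$,
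\[
\operatorname{Im}\nu_k\ge e^{-1/2}\cdot\frac\pi4\cdot\sin(1)\cdot\sqrt k\sum_\lambda\lambda^2\ge\frac{\sqrt k}3\tr\Delta^2 .
\]

(2) For $0\le j\le k$, let $v_j=\tr_0[\Delta_0\Lambda_0^{k-j}W_j\cdots W_1]\,\Phi^{\otimes k}$. Then $v_0=\nu_k\Phi^{\otimes k}$ and $v_k=N_k\Phi^{\otimes k}$. Put $\Delta'=\Delta\Lambda^{k-j}$ and $W'=W_{j-1}\cdots W_1$. We have
\[
v_j-v_{j-1}=\frac i{\sqrt{k+1}}\tr_0\left[\Delta'_0\,(Z_jS_{0j}-\Delta_0)\,W'\right]\Phi^{\otimes k}.
\]
By \eqref{eq:swap} and \eqref{eq:sign}, $\bra\Phi_jZ_jS_{0j}\ket\Phi_j=\Delta_0$. Therefore
\[
v_j-v_{j-1}=\frac i{\sqrt{k+1}}\left(I-\ket\Phi\bra\Phi_j\right)u_j,
\qquad u_j=\tr_0[\Delta'_0Z_jS_{0j}W']\,\Phi^{\otimes k}.
\]
Each earlier difference has register $j$ in the state $\Phi$, so the differences are pairwise orthogonal. Moving $\Delta'_0$ cyclically and using \eqref{eq:swap},
\[
u_j=Z_j\,(W')^{(0\to j)}\,\Delta'_j\,\Phi^{\otimes k}.
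\]
The first two factors are unitary. Also $\Lambda$ is a contraction and a function of $\Delta$, so $\Delta'^\dagger\Delta'\preceq\Delta^2$. Hence $\norm{u_j}^2\le\tr(\mu\Delta^2)$, and $\norm{v_k-v_0}^2\le\frac k{k+1}\tr(\mu\Delta^2)$.
\end{proof}

\section{Sample--Query Trade-off Lower Bounds}\label{sec:lb}

\subsection{Hard Instance}

Fix integers $r\ge d\ge2$ and $m\ge0$. Let $D=\lceil10^8(dr)^{3/2}\rceil$ and $S_0=\{D+1,\dots,D+m\}$.

\begin{definition}\label{def:hard}
In the \emph{yes} world, $\varphi$ is the $d\times r$ matrix $(I_d\mid0)/\sqrt d$. In the \emph{no} world, $\varphi$ is uniform among $d\times r$ matrices with $\norm\varphi_2=1$. In both worlds $\rho=\varphi\varphi^\dagger$. For $y\in[D+m]$, let $P^y$ be independent Haar-random $r\times r$ unitaries, and put $\varphi^y=\varphi P^y$. Define
\[
\ket\psi=\frac1{\sqrt D}\sum_{y\in[D]}\sum_{x\in[d]}\sum_{z\in[r]}\varphi^y_{xz}\,\ket x\ket{z,y}.
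\]
The purifying register has one more basis vector $\ket\bot$, and we name $\ket0=\ket1\ket\bot$. The oracle, on the resulting space $\cQ$, is
\[
U=I-(\ket0-\ket\psi)(\bra0-\bra\psi).
\]
As samples, the algorithm receives the vectors $\varphi^y\in\CC^d\otimes\CC^r$ for $y\in S_0$.
\end{definition}

The vector $\psi$ and the samples are purifications of $\rho$. Since $\psi\perp\ket0$, the oracle is a reflection with $U\ket0=\ket\psi$. By deferring measurements, we may assume that the algorithm alternates fixed unitaries with $q$ controlled uses of $U$, and ends with a projective measurement. Let $p_\yes$ and $p_\no$ be its average acceptance probabilities in the two worlds.

\begin{proposition}\label{prop:adv}
If $q<D$, then
\[
\left|\sqrt{p_\yes}-\sqrt{p_\no}\right|\le\frac mr+q\left(10\sqrt{\frac qD}+\frac2{\sqrt{dr}}+\frac{4\left(\sqrt{m+5q}+8q/d+1\right)}r\right).
\]
\end{proposition}

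\begin{proof}[Proof of Theorem~\ref{thm:lb} and of the lower bounds in Theorem~\ref{thm:main} and Corollary~\ref{cor:hs}]
Let $r=\lfloor d/(144\eps^2)\rfloor\ge d$. By Lemma~\ref{lem:far}, the state of the no world is $\eps$-far from $I/d$ with probability at least $1/36$. Repeat the tester a constant number of times, so that its error is at most $0.01$, and let $m,q$ denote the new totals. Then $p_\yes\ge0.99$ and $p_\no\le1-0.99/36$, so $\sqrt{p_\yes}-\sqrt{p_\no}>0.008$.

For small enough $c$ we have $m\le r/1000$. We may assume $q\le\sqrt{dr}$, as otherwise we are done. Then $10q\sqrt{q/D}\le0.001$, and Proposition~\ref{prop:adv} gives
\[
0.006\le\frac{2q}{\sqrt{dr}}+\frac{32q^2}{dr}+\frac{4q(\sqrt m+\sqrt{5q}+1)}r .
\]
Hence $q=\Omega(\min\{\sqrt{dr},\,r^{2/3},\,r/\sqrt m\})$, which is Theorem~\ref{thm:lb}. The case $m=0$ gives Theorem~\ref{thm:main}.

For Corollary~\ref{cor:hs}, let $r=\lfloor1/(36\delta^2)\rfloor\ge2$, and use the instance on a subspace of dimension $d'=\min\{d,r\}$. The event of Lemma~\ref{lem:far} implies $\norm{\rho-I/d'}_2\ge1/(6\sqrt r)\ge\delta$. Finally, $\min\{\sqrt{d'r},r^{2/3}\}=\min\{\sqrt{dr},r^{2/3}\}$.
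\end{proof}

\subsection{Recording the Queries}

\paragraph{The true evolution.}
In world $w\in\{\yes,\no\}$, let $L^2_w$ be the space of square-integrable functions of $\varphi$ and the $P^y$. We view the state of the algorithm, as a function of these variables, as a unit vector in the tensor product of its own space with $L^2_w$. Define isometries from $L^2_w$ to $\cQ\otimes L^2_w$ by $\iota f=\ket0\otimes f$ and $Mf=\psi f$. A query is the reflection
\[
\mathbf U=I-(\iota-M)(\iota-M)^\dagger .
\]

\paragraph{Records.}
For each $S$ with $S_0\subseteq S\subseteq[D+m]$, let $\cF_S=(\CC^d\otimes\CC^r)^{\otimes S}$. We call its factors \emph{records}, and let $\cF=\bigoplus_S\cF_S$. The \emph{level} of the sector $\cF_S$ is $|S\cap[D]|$. Let $L$ be the operator that multiplies each sector by its level. Define a linear map $\Mon:\cF\to L^2_w$ by
\[
\Mon\Big(\bigotimes_{y\in S}\ket{x_y,z_y}\Big)=\prod_{y\in S}\sqrt{dr}\,\varphi^y_{x_yz_y}.
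\]
Each $P^y$ is invariant under multiplication by a phase, so different sectors have orthogonal images. The functions $\sqrt r\,P^y_{ez}$ are orthonormal, so for fixed $\varphi$,
\[
\EX\big[\overline{\varphi^y_{xz}}\,\varphi^y_{x'z'}\big]=\delta_{zz'}\,\rho_{x'x}/r .
\]
It follows that $\Mon^\dagger\Mon=I$ in the yes world. In the no world $\Mon^\dagger\Mon=\Gamma$, where $\Gamma$ acts as $\Gamma_S$ on the $\CC^d$ factors of $\cF_S$. We thus have isometries
\[
J_\yes=\Mon,\qquad J_\no=\Mon\,\Gamma^{-1/2},
\]
and the range of each is the span of the monomials.

\paragraph{The recorded oracles.}
For $f\in\cF_S$ of level $t<D$, define the opening of a record by
\[
O_\yes f=\frac1{\sqrt{(D-t)\,dr}}\sum_{y\in[D]\setminus S}\ \sum_{x,z}\ket x\ket{z,y}\otimes\big(f\otimes\ket{x,z}_y\big)\ \in\ \cQ\otimes\cF .
\]
This is an isometry. We define operators $Y$ and $R$ on $\cQ\otimes\cF$ as follows. On $\ket x\ket{z,y}\otimes\cF_S$ with $y\in S$, they act as the operators $Y_{S\setminus\{y\},y}$ and $R_{S\setminus\{y\},y}$ of \eqref{eq:jucys} on the $\CC^d$ factors of the records. Elsewhere $Y=0$ and $R=I$. By \eqref{eq:jucys},
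\[
O_\no:=\Gamma^{1/2}O_\yes\Gamma^{-1/2}=R^{1/2}O_\yes .
\]
The new record is maximally mixed and $\tr_yY_{S,y}=0$. So $O_\yes^\dagger YO_\yes=0$, and $O_\no$ is also an isometry.

Let $V_w=\iota-O_w$, where $\iota f=\ket0\otimes f$ and the domain consists of the levels below $D$. Then $V_w^\dagger V_w=2I$, so
\[
U_w=I-V_wV_w^\dagger
\]
is a reflection on $\cQ\otimes\cF$. It raises the level by at most one.

\paragraph{Energy.}
Let $\{t_\alpha\}$ be an orthonormal basis of the traceless Hermitian $d\times d$ matrices. Then $\sum_\alpha t_\alpha\otimes t_\alpha$ is the swap minus $I/d$, and $\sum_\alpha t_\alpha^2=(d-1/d)I$. Put
\[
T^S_\alpha=\sum_{j\in S}t_\alpha^{(j)},\qquad C_S=\frac1d\sum_\alpha(T^S_\alpha)^2 .
\]
Since $Y_{S,y}=\sum_\alpha T^S_\alpha\otimes t_\alpha^{(y)}$, we have
\begin{equation}\label{eq:energy}
\frac1d\tr_yY_{S,y}^2=C_S,\qquad C_{S\cup\{y\}}=C_S+\frac2dY_{S,y}+\left(1-\frac1{d^2}\right)I .
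\end{equation}
Let $C$ act as $C_S$ on $\cF_S$, and write $\norm\xi_C=\norm{C^{1/2}\xi}$. The \emph{energy} of $\xi$ is $\norm\xi_C^2$.

\subsection{Bounding the Advantage}

We need four lemmas, which are proved in Section~\ref{sec:lb-deferred}. In the first three, $\xi$ lies in $\cQ\otimes\cF$ tensored with any workspace. The workspace plays no role in their proofs.

\begin{lemma}[Recording is accurate]\label{lem:record}
If $\xi$ is supported on levels at most $q-1$, where $q<D$, then $\norm{\mathbf UJ_w\xi-J_wU_w\xi}$ is at most $5\sqrt{q/D}\,\norm\xi$ for $w=\yes$, and at most $(5\sqrt{q/D}+2/\sqrt{dr})\norm\xi$ for $w=\no$.
\end{lemma}

\begin{lemma}[Cost of one query]\label{lem:cost}
$\norm{(U_\no-U_\yes)\xi}\le4(\norm\xi_C+\norm\xi)/r$.
\end{lemma}

\begin{lemma}[Energy grows slowly]\label{lem:speed}
$\norm{U_\yes\xi}_C^2\le\norm\xi_C^2+\frac8d\norm\xi_C\norm\xi+5\norm\xi^2$.
\end{lemma}

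Let $\xi_0$ be the maximally entangled state between the $m$ sample registers of the algorithm and $\cF_{S_0}$, with all other registers in their initial state.

\begin{lemma}[Cost of the samples]\label{lem:samples}
$\norm{\xi_0}_C^2\le m$ and $\norm{\Gamma^{1/2}\xi_0-\xi_0}\le m/r$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:adv}]
Run the algorithm from $\xi_0$ with $U_\yes$ in place of its oracle, and let $\xi_t$ be the state after $t$ queries. It is supported on levels at most $t$. The unitaries of the algorithm commute with $C$ and with $J_w$. For a controlled query, we apply the lemmas to the component in which the control is on.

Let $e=\max_{t\le q}\norm{\xi_t}_C$. By Lemmas~\ref{lem:speed} and~\ref{lem:samples}, $e^2\le m+5q+8qe/d$. Hence
\[
e\le\sqrt{m+5q}+8q/d .
\]
Let $\Psi^w_t$ be the true state in world $w$ after $t$ queries. The initial state is $\Mon\,\xi_0$, that is, $\Psi_0^\yes=J_\yes\xi_0$ and $\Psi_0^\no=J_\no\Gamma^{1/2}\xi_0$. The true evolution is unitary. So a query increases $\norm{\Psi^w_t-J_w\xi_t}$ by at most $\norm{(\mathbf UJ_w-J_wU_\yes)\xi}$, where $\xi$ is the component of the recorded state that is queried. Lemmas~\ref{lem:record}, \ref{lem:cost} and~\ref{lem:samples} give
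\[
\norm{\Psi_q^\yes-J_\yes\xi_q}\le5q\sqrt{\frac qD},\qquad
\norm{\Psi_q^\no-J_\no\xi_q}\le\frac mr+q\left(5\sqrt{\frac qD}+\frac2{\sqrt{dr}}+\frac{4(e+1)}r\right).
\]
Let $\Pi$ be the accepting projector, including the final unitary. Then $\sqrt{p_w}=\norm{\Pi\Psi_q^w}$, while $\norm{\Pi J_w\xi_q}=\norm{\Pi\xi_q}$ is the same in both worlds. The triangle inequality finishes the proof.
\end{proof}

\subsection{Deferred Proofs for the Lower Bound}\label{sec:lb-deferred}

\begin{proof}[Proof of Lemma~\ref{lem:record}]
We drop the subscript $w$ and let $\norm\xi=1$. Expanding the two reflections gives
\begin{equation}\label{eq:split}
(\mathbf UJ-JU)\xi=(\iota-M)(M^\dagger J-JO^\dagger)\xi+(MJ-JO)V^\dagger\xi .
\end{equation}

\emph{Opening.} Multiply a monomial of sector $S$ by $\varphi^y_{xz}$. If $y\notin S$, we get $(dr)^{-1/2}$ times a monomial of sector $S\cup\{y\}$. If $y\in S$, we get a function of degree two in $P^y$, which is orthogonal to every monomial by phase invariance. Therefore
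\begin{equation}\label{eq:compress}
J^\dagger MJ=O\sqrt{1-L/D},
\end{equation}
where the right side is read as $0$ on level $D$. Both $MJ$ and $JO$ are isometries. So for $f$ supported on levels below $q$,
\[
\norm{(MJ-JO)f}^2=2\big\langle f,(1-\sqrt{1-L/D})f\big\rangle\le\frac{2q}D\norm f^2 .
\]
The second term of \eqref{eq:split} thus has norm at most $2\sqrt{q/D}$.

\emph{Closing.} By \eqref{eq:compress}, $\norm{JJ^\dagger M^\dagger J\xi-JO^\dagger\xi}\le q/D$. We claim that
\begin{equation}\label{eq:leak}
\norm{(I-JJ^\dagger)M^\dagger J\xi}\le\sqrt{q/D}+\kappa,
\end{equation}
where $\kappa=0$ in the yes world and $\kappa=1/\sqrt{dr}$ in the no world. Given this, the first term of \eqref{eq:split} has norm at most $\sqrt2\,(2\sqrt{q/D}+\kappa)$, and the lemma follows.

To prove \eqref{eq:leak}, let $f^y_{xz}\in L^2_w$ be the coefficient of $\ket x\ket{z,y}$ in $J\xi$. Let $a_y^2=\sum_{x,z}\norm{f^y_{xz}}^2$, so that $\sum_ya_y^2\le1$. Then
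\[
M^\dagger J\xi=\frac1{\sqrt D}\sum_{y\in[D]}g_y,\qquad g_y=\sum_{x,z}\overline{\varphi^y_{xz}}\,f^y_{xz}.
\]
Since $\norm{\varphi^y}_2=1$, Cauchy--Schwarz gives $\norm{g_y}\le a_y$. Let $\EX_y$ denote averaging over $P^y$ alone, and write $g_y=g'_y+\EX_yg_y$.

Each $g'_y$ is a sum of functions that depend on at most $q$ of the variables $P^1,\dots,P^D$. In the orthogonal (Efron--Stein) decomposition with respect to these variables, $g'_y$ therefore has components $(g'_y)_A$ only on sets $A\ni y$ with $|A|\le q$. Hence
\[
\Big\lVert\sum_yg'_y\Big\rVert^2=\sum_A\Big\lVert\sum_{y\in A}(g'_y)_A\Big\rVert^2\le q\sum_y\norm{g'_y}^2\le q .
\]
This accounts for the term $\sqrt{q/D}$. As $\sum_ya_y\le\sqrt D$, it remains to show that each $\EX_yg_y$ is within $\kappa a_y$ of the span of the monomials.

Fix $y$. Only the sectors that contain $y$ contribute to $\EX_yg_y$. Their part of $f^y_{xz}$ has the form
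\[
\sum_{e,z'\in[r]}\sqrt r\,P^y_{ez'}\,h^{zz'}_{xe},\qquad h^{zz'}_{xe}=\sum_{x'}\varphi_{x'e}F^{zz'}_{xx'},
\]
where each $F^{zz'}_{xx'}$ is a combination of monomials that do not involve $y$. By orthonormality, $\sum\norm{h^{zz'}_{xe}}^2\le a_y^2$. Averaging over $P^y$ gives
\[
\EX_yg_y=\sum_{x,e}\bar\varphi_{xe}h_{xe},\qquad
h_{xe}=\frac1{\sqrt r}\sum_zh^{zz}_{xe}=\sum_{x'}\varphi_{x'e}F_{xx'},
\]
where $F_{xx'}=r^{-1/2}\sum_zF^{zz}_{xx'}$. By Cauchy--Schwarz, $\sum_{x,e}\norm{h_{xe}}^2\le a_y^2$.

In the yes world, $\sum_e\bar\varphi_{xe}\varphi_{x'e}=\delta_{xx'}/d$. So $\EX_yg_y$ lies in the span.

In the no world, split the $F_{xx'}$ by sector. Functions built from different sectors are orthogonal by phase invariance, so we may treat one sector at a time. For fixed unitaries, the $h_{xe}$ are homogeneous holomorphic polynomials in $\varphi$ of a common degree $k\ge1$. Apply Lemma~\ref{lem:sphere} with $n=dr$, and average over the unitaries. It shows that $\sum\bar\varphi_{xe}h_{xe}$ is within $(\sum\norm{h_{xe}}^2/dr)^{1/2}$ of $(dr+k-1)^{-1}$ times
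\[
\sum_{x,e}\frac{\partial h_{xe}}{\partial\varphi_{xe}}
=\sum_{x,x'}\Big(r\,\delta_{xx'}+\sum_e\varphi_{x'e}\frac{\partial}{\partial\varphi_{xe}}\Big)F_{xx'} .
\]
The derivation $\sum_e\varphi_{x'e}\,\partial/\partial\varphi_{xe}$ sends $\varphi^j_{x''z}$ to $\delta_{xx''}\varphi^j_{x'z}$. So it preserves the span of the monomials of each sector, and the displayed function lies in that span. This proves \eqref{eq:leak}.
\end{proof}

The next two proofs share some estimates. Write $O=O_\yes$ and $V=V_\yes$. Let $C^-$ act on $\ket x\ket{z,y}\otimes\cF_S$ as $C_{S\setminus\{y\}}$, and as $C$ on the rest of $\cQ\otimes\cF$. Then $C^-O=OC$. Also $C^-$ commutes with $Y$ and $R$, because each $C_S$ is a combination of permutations of $S$. By \eqref{eq:energy},
\begin{equation}\label{eq:e1}
\norm{YOf}=\norm f_C .
\end{equation}
For $y\in S$ we have $T_\alpha^{S\setminus\{y\}}=T_\alpha^S-t_\alpha^{(y)}$, and $\sum_\alpha t_\alpha^2\preceq dI$. The triangle inequality for vectors indexed by $\alpha$ gives
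\begin{equation}\label{eq:e2}
\norm{(C^-)^{1/2}\xi}\le\norm\xi_C+\norm\xi .
\end{equation}
Since $C^{1/2}O^\dagger=O^\dagger(C^-)^{1/2}$, it follows that
\begin{equation}\label{eq:e3}
\norm{V^\dagger\xi}_C\le\norm{\iota^\dagger\xi}_C+\norm{O^\dagger\xi}_C\le2\norm\xi_C+\norm\xi .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:cost}]
Let $B=O_\no-O=(R^{1/2}-I)O$. For $u\ge0$ we have $|\sqrt u-1|\le|u-1|$. So \eqref{eq:jucys} and \eqref{eq:e1} give
\[
\norm{Bf}\le\norm{YOf}/r=\norm f_C/r .
\]
Next we bound $B^\dagger$. The operator $B$ vanishes on $\ker C$, and $BC^{1/2}=(C^-)^{1/2}B$. Any $f\perp\ker C$ equals $C^{1/2}f'$ for some $f'$, and then $\norm{Bf'}\le\norm f/r$. Thus
\[
|\langle Bf,\xi\rangle|=|\langle Bf',(C^-)^{1/2}\xi\rangle|\le\norm f\,\norm{(C^-)^{1/2}\xi}/r .
\]
By \eqref{eq:e2}, $\norm{B^\dagger\xi}\le(\norm\xi_C+\norm\xi)/r$. Finally, $V_\no=V-B$, so $U_\no-U_\yes=V_\no B^\dagger+BV^\dagger$. With \eqref{eq:e3},
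\[
\norm{(U_\no-U_\yes)\xi}\le\frac{\sqrt2\,(\norm\xi_C+\norm\xi)+2\norm\xi_C+\norm\xi}r\le\frac{4(\norm\xi_C+\norm\xi)}r .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:speed}]
Let $E=VC-CV=(C-C^-)O$. By \eqref{eq:energy}, $E=(\frac2dY+1-d^{-2})O$. So \eqref{eq:e1} gives $\norm{Ef}\le\frac2d\norm f_C+\norm f$. Write $U=U_\yes$. Direct expansion shows that $CU-UC=EV^\dagger-VE^\dagger$ and $V^\dagger U=-V^\dagger$. Hence
\[
\norm{U\xi}_C^2-\norm\xi_C^2=\langle U\xi,(CU-UC)\xi\rangle=\langle U\xi,EV^\dagger\xi\rangle+\langle EV^\dagger\xi,\xi\rangle .
\]
By \eqref{eq:e3} and $d\ge2$, this is at most
\[
2\norm\xi\left(\frac2d\big(2\norm\xi_C+\norm\xi\big)+\sqrt2\,\norm\xi\right)\le\frac8d\norm\xi_C\norm\xi+5\norm\xi^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:samples}]
The records of $\xi_0$ are maximally mixed, so \eqref{eq:energy} gives $\norm{\xi_0}_C^2=m(1-d^{-2})$. Also
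\[
\norm{\Gamma^{1/2}\xi_0-\xi_0}^2=d^{-m}\tr\big[(\Gamma_{S_0}^{1/2}-I)^2\big].
\]
This is $\sum_i(\sqrt{a_i}-\sqrt{b_i})^2$, where $a$ is the spectrum of the state $\Gamma_{S_0}/d^m=\EX\rho^{\otimes m}$ and $b$ is the uniform distribution. It is therefore at most the Kullback--Leibler divergence of $a$ from $b$, which equals $\tr[\EX\rho^{\otimes m}\ln\Gamma_{S_0}]$.

Number the samples $1,\dots,m$. By \eqref{eq:jucys}, $\ln\Gamma_{S_0}=\sum_{k=0}^{m-1}\ln R_{[k],k+1}$. Using $\ln u\le u-1$ and \eqref{eq:purity}, the divergence is at most
\[
\sum_{k=0}^{m-1}\frac{k\,(\EX\tr\rho^2-1/d)}{r+k/d}\le\sum_{k=0}^{m-1}\frac k{r^2}\le\frac{m^2}{r^2}.\qedhere
\]
\end{proof}

\begin{thebibliography}{BBBV97}
\small
\bibitem[AMR20]{AMR20} G. Alagic, C. Majenz and A. Russell. Efficient simulation of random states and random unitaries. EUROCRYPT 2020.
\bibitem[BBBV97]{BBBV97} C. Bennett, E. Bernstein, G. Brassard and U. Vazirani. Strengths and weaknesses of quantum computing. \emph{SIAM J. Comput.}, 1997.
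\bibitem[BBHT98]{BBHT98} M. Boyer, G. Brassard, P. H{\o}yer and A. Tapp. Tight bounds on quantum searching. \emph{Fortschr. Phys.}, 1998.
\bibitem[BHH11]{BHH11} S. Bravyi, A. Harrow and A. Hassidim. Quantum algorithms for testing properties of distributions. \emph{IEEE Trans. Inf. Theory}, 2011.
\bibitem[BHT98]{BHT98} G. Brassard, P. H{\o}yer and A. Tapp. Quantum cryptanalysis of hash and claw-free functions. LATIN 1998.
\bibitem[BOW19]{BOW19} C. B\u{a}descu, R. O'Donnell and J. Wright. Quantum state certification. STOC 2019.
\bibitem[BY25]{BY25} H. Black and C. Ye. Distribution testing in the presence of arbitrarily dominant noise with verification queries. arXiv, September 2025.
\bibitem[CKO25]{CKO25} C. Canonne, R. Kothari and R. O'Donnell. Uniformity testing when you have the source code. arXiv:2411.04972.
\bibitem[CWZ25]{CWZ25} K. Chen, Q. Wang and Z. Zhang. A list of complexity bounds for property testing by quantum sample-to-query lifting. arXiv:2512.01971.
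\bibitem[GL20]{GL20} A. Gily\'en and T. Li. Distributional property testing in a quantum world. ITCS 2020. arXiv:1902.00814.
\bibitem[JLS18]{JLS18} Z. Ji, Y.-K. Liu and F. Song. Pseudorandom quantum states. CRYPTO 2018.
\bibitem[Juc74]{Juc74} A.-A. Jucys. Symmetric polynomials and the center of the symmetric group ring. \emph{Rep. Math. Phys.}, 1974.
\bibitem[KLL+17]{KLL17} S. Kimmel, C. Lin, G. H. Low, M. Ozols and T. Yoder. Hamiltonian simulation with optimal sample complexity. \emph{npj Quantum Inf.}, 2017.
\bibitem[LC19]{LC19} G. H. Low and I. Chuang. Hamiltonian simulation by qubitization. \emph{Quantum}, 2019.
\bibitem[LMR14]{LMR14} S. Lloyd, M. Mohseni and P. Rebentrost. Quantum principal component analysis. \emph{Nature Physics}, 2014.
\bibitem[LWL24]{LWL24} J. Luo, Q. Wang and L. Li. Succinct quantum testers for closeness and $k$-wise uniformity of probability distributions. arXiv:2304.12916.
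\bibitem[MH25]{MH25} F. Ma and H.-Y. Huang. How to construct random unitaries. STOC 2025.
\bibitem[OW15]{OW15} R. O'Donnell and J. Wright. Quantum spectrum testing. STOC 2015.
\bibitem[TWZ25]{TWZ25} E. Tang, J. Wright and M. Zhandry. Conjugate queries can help. arXiv, 2025.
\bibitem[Wan26]{Wan26} Q. Wang. A unified complexity framework for quantum property testing. arXiv:2608.02600.
\bibitem[WZ25]{WZ25} Q. Wang and Z. Zhang. Quantum lower bounds by sample-to-query lifting. \emph{SIAM J. Comput.}, 2025.
\bibitem[Zha19]{Zha19} M. Zhandry. How to record quantum queries, and applications to quantum indifferentiability. CRYPTO 2019.
\bibitem[ZS01]{ZS01} K. \.Zyczkowski and H.-J. Sommers. Induced measures in the space of mixed quantum states. \emph{J. Phys. A}, 2001.
\end{thebibliography}

\appendix
\section{Omitted Proofs}\label{sec:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:amp}]
Let $n=\lceil1/\eta\rceil$ and choose $t$ uniformly from $\{0,\dots,n-1\}$. Apply $\cU$, then apply $\cU(2\Pi-I)\cU^\dagger(I-2\Pi')$ a total of $t$ times, and fire if a measurement finds the state in the range of $\Pi'$.

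By Jordan's lemma, the right singular vectors of $N$ evolve in mutually orthogonal subspaces of dimension at most two. One with singular value $\sin\theta$ fires with probability $\sin^2((2t+1)\theta)$, which is $0$ if $\theta=0$ and $1$ if $\theta=\pi/2$. Otherwise the average over $t$ is
\[
\frac12-\frac{\sin4n\theta}{4n\sin2\theta}.
\]
If $\sin\theta\ge\eta$ and $\theta\le\pi/4$, then $n\sin2\theta\ge1$, and the average is at least $1/4$. If $\theta=\pi/2-\beta$ with $0<\beta<\pi/4$, the average is $\frac12+\sin(4n\beta)/(4n\sin2\beta)$. This is at least $1/2$ when $4n\beta\le\pi$. Otherwise $n\sin2\beta\ge4n\beta/\pi>1$, and it is at least $1/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
Write $\varphi=G/\norm G_2$, where $G$ has independent standard complex Gaussian entries. The norm $\norm G_2$ is independent of $\varphi$. Split the rows of $G$ into blocks $G_1,G_2$ of sizes $d_1=\lfloor d/2\rfloor$ and $d_2=\lceil d/2\rceil$, and let $H=G_1G_2^\dagger$. The trace norm of a Hermitian matrix is at least twice that of an off-diagonal block. So, with $X=\norm{\rho-I/d}_1$,
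\[
dr\,\EX X=\EX\big\lVert GG^\dagger-\norm G_2^2\,I/d\big\rVert_1\ge2\,\EX\norm H_1 .
\]
Wick's formula gives $\EX\norm H_2^2=d_1d_2r$ and $\EX\norm H_4^4=d_1d_2r\,(dr+d_1d_2+1)$. We have $d_1d_2\ge2d^2/9$ and $d_1d_2+1\le dr/2$. By H\"older's inequality,
\[
\EX\norm H_1\ge\frac{(\EX\norm H_2^2)^{3/2}}{(\EX\norm H_4^4)^{1/2}}\ge\frac{2d^2r}{9\sqrt{3dr/2}} .
\]
Hence $\EX X\ge\frac13\sqrt{d/r}$. By \eqref{eq:purity}, $\EX X^2\le d/r$. The Paley--Zygmund inequality gives $\Pr[X\ge\frac12\EX X]\ge1/36$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sphere}]
Let $u=\sum_a\bar\varphi_ah_a$ and $v=\sum_a\partial_ah_a$. First evaluate these polynomials at a standard complex Gaussian vector $g$, and put $\alpha=\EX|v(g)|^2$ and $\beta=\sum_a\EX|h_a(g)|^2$. Integration by parts, $\EX[\bar g_aF]=\EX[\partial_aF]$, gives
\[
\EX[u\bar v]=\alpha,\qquad
\EX|u|^2=\sum_{a,b}\EX\big[\partial_a(h_ag_b)\,\bar h_b\big]=\beta+\EX[v\bar u]=\alpha+\beta .
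\]
Since $\EX\norm g^{2j}=(n)_j$, on the unit sphere we have
\[
\EX|u|^2=\frac{\alpha+\beta}{(n)_{k+1}},\qquad\EX[u\bar v]=\frac\alpha{(n)_k},\qquad\EX|v|^2=\frac\alpha{(n)_{k-1}},\qquad\sum_a\EX|h_a|^2=\frac\beta{(n)_k}.
\]
Therefore
\[
\EX\left|u-\frac v{n+k-1}\right|^2=\frac{\alpha+\beta}{(n)_{k+1}}-\frac\alpha{(n)_k\,(n+k-1)}\le\frac\beta{(n)_{k+1}}=\frac1{n+k}\sum_a\EX|h_a|^2 .\qedhere
\]
\end{proof}

\end{document}
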